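# Conformal invariance of critical long-range percolation below the upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider critical spread-out Bernoulli percolation on $\mathbb Z^d$, $2\le d\le5$, with edge probabilities decaying like $|x-y|^{-d-\alpha}$ and $\alpha$ slightly larger than $d/3$. This model is below its upper critical dimension. We prove that all its connectivity functions have non-zero scaling limits and that these limits are Möbius covariant. We also prove that the exponents $\gamma$ and $\nu$ exist, and that Sak's prediction and hyperscaling hold.

## 1. Results

Fix $d\in\{2,3,4,5\}$ and a smooth, radial, radially decreasing probability density $p$ supported in the unit ball. Put
$$j_s(x)=\alpha s^{-d-\alpha}p(x/s),\qquad J_{r,R}=\int_r^R j_s\,\frac{ds}s .$$
The kernel $J_{\ell,\infty}(x)$ is a constant multiple of $|x|^{-d-\alpha}$ for $|x|\ge\ell$. Join distinct $x,y\in\mathbb Z^d$ independently with probability $1-\exp(-\beta J_{\ell,\infty}(x-y))$, and let $\beta_c$ be the critical point. Write
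$$\varepsilon=3\alpha-d,\qquad D=\frac{d+\alpha}2,\qquad \Delta=\frac{d-\alpha}2 .$$
The model is below its upper critical dimension when $\varepsilon>0$.

Let $\pi$ be a partition of $\{1,\dots,k\}$ without singletons. Let $G_\pi(x_1,\dots,x_k)$ be the critical probability that $x_a\leftrightarrow x_b$ whenever $a,b$ are in the same block. The one-block partition gives the usual $k$-point function.

**Theorem 1.** There are $\varepsilon_0>0$ and $\ell_0<\infty$, depending only on $d$ and $p$, such that the following hold for $0<\varepsilon\le\varepsilon_0$ and $\ell\ge\ell_0$.

(a) For every $\pi$, the measures $N^{-kD}\sum_xG_\pi(x)\delta_{x/N}$ converge vaguely, as the real parameter $N\to\infty$, to a non-zero Radon measure $T_\pi$.

(b) For every Möbius transformation $\psi$, with local dilation factor $|\psi'|$,
$$\int\Phi(\psi x_1,\dots,\psi x_k)\prod_a|\psi'(x_a)|^{D}\,dT_\pi=\int\Phi\,dT_\pi$$
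whenever $\Phi$ and $\Phi\circ\psi$ are continuous and compactly supported. That is, $T_\pi$ is conformally covariant with scaling dimension $\Delta$.

(c) The limiting two- and three-point functions have densities
$$C_2|x-y|^{-2\Delta}\quad\text{and}\quad C_3\big(|x-y||y-z||z-x|\big)^{-\Delta},\qquad C_2,C_3>0.$$

**Theorem 2.** Under the same hypotheses, Hutchcroft's correlation length condition (CL) holds. In particular, if $K$ is the cluster of the origin,
$$\mathbb P_{\beta_c}(x\leftrightarrow y)\asymp|x-y|^{-d+\alpha},\qquad \mathbb P_{\beta_c}(|K|\ge n)\asymp n^{-(d-\alpha)/(d+\alpha)}.$$
Moreover, there is $\gamma$ such that $\mathbb E_\beta|K|=(\beta_c-\beta)^{-\gamma+o(1)}$ as $\beta\uparrow\beta_c$. The correlation length exponent $\nu$ and the gap exponent exist and equal $\gamma/\alpha$ and $D\gamma/\alpha$.

The theorems are perturbative, and the convergence is that of measures. We do not prove that the limit is independent of $p$ and $\ell$.

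### Previous work

The best previous results in this regime are Hutchcroft's [H2]. Assuming (CL), he determined the volume tail and the $k$-point functions up to constants, and showed that the latter are comparable to a Möbius covariant function. He proved the scaling relations assuming in addition that one near-critical exponent exists. Below the upper critical dimension, (CL) and Sak's prediction $\eta=2-\alpha$ [Sak] were known only for $\alpha<1$, hence in no case with $d\ge3$. Existence of the scaling limit, its scale, rotation and conformal invariance, and existence of $\gamma$ were open in every dimension.

At and above the upper critical dimension the limits are of mean-field type [H1, H3, CCHS]. For site percolation on the triangular lattice, conformal invariance is due to Smirnov [Sm] and covariance of the $k$-point functions to Camia [Ca]. In dimensions $3$, $4$ and $5$, Cai and Ding [CD] recently proved conformal invariance for critical loop soup clusters, a dependent model tied to the Gaussian free field.

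For long-range field theories, non-Gaussian fixed points and exponents have been obtained rigorously [BMS, Sl, GMRS], and conformal invariance has been derived to all orders of perturbation theory [PRRZ]. We know of no earlier proof of conformal invariance for a Bernoulli percolation model in three dimensions with non-mean-field behaviour.

### Method

We add edges in order of scale. Section 3 shows that an effective coupling $g$ stays small at criticality. The flow equations and the second-order calculation there follow ideas of Hutchcroft [H0, H1, H3].

The main new step is Section 4. It shows that the linearised renormalisation map contracts, apart from two directions given by the second and third moments of the cluster volume. The weighted norms are inspired by the large-field regulators of [BMS, Sl], but we work directly with clusters.

In a Poisson version of the model, an infinitesimal Möbius transformation acts as a local perturbation $\Theta$. This is the analogue of the broken Ward identity of [PRRZ]. Criticality removes the first direction from $\Theta$. Its component in the second is the derivative of $\log g$, which either decays quickly or has a fixed sign. So $\Theta$ is integrable over scales, and this gives both convergence and conformal invariance. An interpolation transfers the result to $\mathbb Z^d$.

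## 2. Set-up

A *model* has parameters $q\in[0,1]$, $w>0$ and $\ell\geq1$. Its vertices are a Poisson process of intensity $q$ together with the sites of $\mathbb Z^d$, each retained with probability $1-q$. The vertex intensity $m$ gives mass $1$ to $Q=[-\frac12,\frac12)^d$. Two vertices $x,y$ are joined by a Poisson process of edges labelled by scales $s\ge\ell$, with intensity $w^2j_s(x-y)\,ds/s$. Thus $q=0$ is the lattice model with $\beta=w^2$. We call $q=1$ the Poisson model.

We identify a cluster with the measure $\mu=w\sum_x\delta_x$, of total mass $|\mu|$. Let $\mathcal C_r$ be the family of clusters formed by edges of scale at most $r$, and let $\mathcal N_r$ be its intensity measure. A dot denotes $r\,d/dr$. In logarithmic scale, clusters $\mu,\nu$ merge at rate $\langle\mu,j_r\nu\rangle=\iint j_r(x-y)\mu(dx)\nu(dy)$. Define
$$S_n=\int\mu(Q)|\mu|^{n-1}\mathcal N_r(d\mu),\qquad M=\frac{S_3}{S_2},\qquad u=\frac{S_2}{r^{\alpha}},\qquad g=\Big(\frac{S_3}{S_2^3}\Big)^2r^\varepsilon=\frac{M^2}{u^4r^{d+\alpha}} .$$
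For disjoint index sets put
$$\tau_{A_1|\cdots|A_k}=\mathbb E\sum_{\mu_1,\dots,\mu_k\in\mathcal C_r\text{ distinct}}\mu_1^{\otimes A_1}\otimes\dots\otimes\mu_k^{\otimes A_k}.$$

We use Harris's inequality, Russo's formula and their Poisson versions [LP, MR]. When $S_2(r)<\infty$, the graph at scale $r$ is subcritical and of finite range. By the usual finite-size criterion its connection probabilities decay exponentially, locally uniformly in all parameters. This justifies the differentiations below.

An *environment* is a measurable $\rho:\mathbb R^d\to[0,1]$ equal to $1$ outside a bounded set. A superscript $\rho$ means that each vertex $x$ is retained with probability $\rho(x)$. Given the cluster $K$ of a specified vertex, the rest of the graph is distributed as the model in environment $\rho e_K$. Here $e_K(x)$ is the probability that a vertex at $x$ has no edge to $K$, and $e_K=0$ on $K$. Revealing clusters one at a time gives
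$$\tau^\rho_{A_1|\cdots|A_k}\le\tau_{A_1}\cdots\tau_{A_k}.\tag{2.1}$$
The statistics $\sum_\mu\mu^{\otimes A}$ are increasing. Expanding products of two or three of them and using Harris's inequality gives the upper bounds in
$$0\le\kappa_{A|B}:=\tau_A\tau_B-\tau_{A|B}\le\tau_{AB},\tag{2.2}$$
$$0\le\tau_{A|B}\tau_E-\tau_{A|B|E}\le\tau_{AE}\tau_B+\tau_{BE}\tau_A+\tau_{ABE}.\tag{2.3}$$
Russo's formula gives, with sums over unordered partitions of $A$ into two non-empty sets,
$$\dot\tau_A=\sum_{\{A_1,A_2\}}\int_{y,z}j_r(y-z)\,\tau_{A_1y|A_2z},\tag{2.4}$$
$$\dot\kappa_{A|B}=\int_{y,z}j_r(y-z)\Big[\tau_{Ay|Bz}+\sum_{\{A_1,A_2\}}\big(\tau_{A_1y|A_2z}\tau_B-\tau_{A_1y|A_2z|B}\big)+\text{the same sum for }B\Big].\tag{2.5}$$

Let $\delta>0$ be small. A model is *good up to $R$* if $0<\varepsilon\le\delta^3$, $\ell\ge\delta^{-3}$, and
$$|u_r-1|\le\delta,\qquad g_r\le\delta^2\qquad(\ell\le r\le R).$$
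All estimates concern scales up to which the model is good. Constants $c,C$ depend only on $d$ and $p$. Note that $r^dS_2/M^2\asymp1/g$. In the end we take $\varepsilon_0=\delta^3$ and $\ell_0=2\delta^{-3}$.

## 3. The coupling stays small

**Lemma 3.** For small $\delta$,
$$\dot S_2/S_2=\alpha u+O(g+1/r),\qquad \dot S_3/S_3=3\alpha u+O(g+1/r),\tag{3.1}$$
$$\int\mathcal N_r(d\mu)\int_Q\mu(dx)\int\mu(dy)\,e^{c|\mu|/M+c|x-y|/r}\le CS_2.\tag{3.2}$$

*Proof.* A periodic measure with mass $1$ per cell integrates $j_r$ to $\alpha r^{-\alpha}(1+O(1/r))$. By periodicity, any one of the points in (2.4) may be the one restricted to $Q$. Hence
$$\dot S_n=\frac12\sum_{k=1}^{n-1}\binom nk\Big[\alpha r^{-\alpha}(1+O(1/r))S_{k+1}S_{n-k+1}-K_{k+1,n-k+1}\Big],\tag{3.3}$$
where $K_{a,b}=\int_{y\in Q}j_r(y-z)\,d\kappa_{Ay|Bz}$ with $|A|=a-1$ and $|B|=b-1$. By (2.2), $0\le K_{a,b}\le Cr^{-d-\alpha}S_{a+b}$.

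We claim that $S_n\le2^{n-3}(2n-5)!!\,M^{n-2}S_2$ for $n\ge3$. This is an identity for $n=3$ and is strict at $r=\ell$ for $n\ge4$. While it holds for $n=4,5$, equation (3.3) gives (3.1), so the right side has logarithmic derivative $(2n-3)\alpha u+O(n\delta^2)$. At a first scale of equality, (3.3) and the identity
$$\tfrac12\sum_{k=2}^{n-2}\tbinom nk(2k-3)!!\,(2n-2k-3)!!=(n-3)(2n-5)!!$$
give $\dot S_n/S_n\le(n+\frac{n-3}2)\alpha u+O(n\delta^2)$. This is smaller, a contradiction. The claim follows for $n=4,5$ together, and then for all $n$ by induction. It gives the exponential moment of $|\mu|/M$.

For the spatial moment let $h(z)=\tau_{12}(Q\times(z+Q))$ for $z\in\mathbb Z^d$. At scale $s$ we have $\dot h\le h*j^+*h$, where $j^+(z)$ is the supremum of $j_s$ on $z+Q-Q$. Both functions are even. Thus $Y=S_2^{-1}\sum_z(\cosh(k\cdot z)-1)h(z)$ satisfies
$$\dot Y\le(\alpha+C\delta)\big[(1+Y)^2\cosh(2|k|s)-1\big]-(\alpha-C\delta)Y\le1.8\,Y+C|k|^2s^2$$
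while $Y\le0.01$ and $|k|s\le1$, because $\alpha<1.7$. Since $Y=0$ at $s=\ell$, we get $Y\le C|k|^2s^2$ for $|k|s\le c$. Cauchy–Schwarz now gives (3.2). ∎

**Lemma 4.** For small $\delta$ and $r\ge\ell/\delta$, we have $\dot g/g\le\varepsilon-cg+C/r$.

*Proof.* By (3.3),
$$\dot g/g=\varepsilon+O(1/r)-6(K_{3,2}-MK_{2,2})/S_3 .$$
It suffices to show that every sequence of models and scales $r\ge\ell/\delta$ with $\delta\to0$ has a subsequence along which $(K_{3,2}-MK_{2,2})/(gS_3)$ has a positive limit.

Measure lengths in units of $r$. Divide each $n$-point measure $\tau_A$ or $\kappa_{A|B}$ at scale $sr$, $0<s\le1$, by $r^dS_2(r)M_r^{n-2}$. By Lemma 3 and (2.2)–(2.5), these measures are locally bounded and equicontinuous in $s$, and have uniform exponential tails in relative positions. Pass to a subsequential limit. It is translation invariant and even, has mass $O(s^{(2n-3)\alpha})$ per unit volume, and has exponential tails on scale $s$.

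We next find the limiting equations. Replacing $\tau_{A_1y|A_2z}$ in (2.4), or $\tau_{Ay|Bz}$ in (2.5), by a product costs $O(g)$. For the remaining terms of (2.5), let $f(\mu)$ be a product of at least two factors $\mu(\phi)/M$, with $\phi\geq0$ bounded and compactly supported. Then $\mathcal N(f^k)=O(1/g)$. Put $X=\sum_\mu f(\mu)$. Revealing one cluster shows that, for increasing $\Phi$,
$$\mathbb E[X\Phi(X)]\le\int f(\mu)\,\mathbb E\,\Phi(X+f(\mu))\,\mathcal N(d\mu).$$
Taking $\Phi(x)=x-\mathbb EX$ and then its cube gives
$$\mathbb E(X-\mathbb EX)^4\le3\mathcal N(f^2)^2+\mathcal N(f^4)=O(g^{-2}).$$
Third joint cumulants of such statistics are therefore $O(g^{-3/2})$. Up to sign and terms of order $1/g$, these cumulants are the values of
$$\tau_{A|B}\tau_E-\tau_{A|B|E}-\kappa_{A|E}\tau_B-\kappa_{B|E}\tau_A$$
on product test functions. In (2.5) this measure is normalised by a factor of order $g^2$, so it vanishes in the limit. The tails in $y,z$ are controlled by (2.3).

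Now take Fourier transforms in the limit. Let $b,t_3,t_4$ be the transforms of the two-, three- and four-point measures, with momenta $k,-k$ at two points and $0$ at the others. Define $\kappa_{22},\kappa_{32}$ likewise, with one non-zero momentum in each group. At $k=0$, (3.1) gives $b=a:=s^\alpha$ and $t_3=a^3$. With $e=\hat j_s(k)$ and $e_0=\hat j_s(0)=\alpha/a$, the equations are
$$\dot b=eb^2,\qquad\dot t_3=(e_0a+2eb)t_3,\qquad\dot t_4=2(e_0a+eb)t_4+e_0a^3t_3+2et_3^2,$$
$$\dot\kappa_{22}=2(e_0a+eb)\kappa_{22}+et_3^2,\qquad\dot\kappa_{32}=(3e_0a+2eb)\kappa_{32}+(e_0a^3+2et_3)\kappa_{22}+et_3t_4 .$$
Substitution shows that they are solved by
$$t_3=ab^2,\qquad t_4=a^3b^2+2a^2b^3,\qquad\kappa_{22}=a^2b^3,\qquad\kappa_{32}=a^4b^3+2a^3b^4 .$$
This is the actual solution. Indeed, taking the equations in order, the error in an $n$-point quantity solves a homogeneous linear equation with coefficient at most $n\alpha$ in absolute value. The error is also $o(s^{n\alpha})$ as $s\to0$. For $n=3$ this is because both sides are $a^3(1+O(|k|s))$, and for $n=4,5$ because $2n-3>n$. So the error vanishes.

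At $s=1$ we get $\kappa_{32}-\kappa_{22}=2b^4$, where $b$ is the transform of a symmetric probability measure $\Gamma$. The required limit is $2\int j_1\,d\Gamma^{*4}$. It is positive because $0$ is in the support of $\Gamma^{*4}$. ∎

**Lemma 5.** In a good model, $c\min(\varepsilon,\ell^{-d})\le g\le\delta^2/2$. If $|u-1|\ge C\delta^2$, then $|u-1|$ increases at rate at least $\alpha|u-1|/2$. For each $q$ and $\ell\ge\delta^{-3}$, some $w$ makes the model good at all scales.

*Proof.* We have $g_\ell=u^{-3}\ell^{-d}\le2\delta^6$ and $\dot g/g=\varepsilon+O(g+1/r)$. This gives the lower bound, and gives $g\le4\delta^6$ up to scale $\ell/\delta$. Beyond that scale, Lemma 4 shows that $\dot g<0$ whenever $g\ge\delta^2/4$.

The second assertion follows from $\dot u/u=\alpha(u-1)+O(\delta^2)$.

Now let $u_\ell=w^2\ell^{-\alpha}$ range over $[1-\delta,1+\delta]$. Goodness can end only by a transversal crossing of $u=1+\delta$ or $u=1-\delta$. These two outcomes define disjoint, non-empty, relatively open subsets of an interval, so they do not cover it. ∎

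## 4. The linearised renormalisation step

From now on $L$ is a large constant, $R=\lambda r$ with $\lambda\in[L,L^2]$, and $\delta$ is small depending on $L$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\delta\to0$ with $L$ fixed. Constants $C$ do **not** depend on $L$. By (3.1), up to factors $1+o(1)$,
$$S_2(R)=\lambda^\alpha S_2(r),\qquad M_R=\lambda^{2\alpha}M_r,\qquad g_R=g_r .$$

### 4.1 Observables and norms

A *local polynomial* $P(\mathcal C)$ is a polynomial in finitely many statistics $\sum_{\mu\in\mathcal C}\prod_{a=1}^k\mu(\phi_a)$, with $k\ge2$ and $\phi_a\in C_c^\infty$. Its translate $\theta_zP$ has test functions $\phi_a(z+\cdot)$. An *observable* is a finite linear combination of formal expressions
$$\int\theta_zP(\mathcal C_s)\,\eta(dz)\qquad\text{and}\qquad P_{n,s}=\sum_{\mu\in\mathcal C_s}(|\mu|/M_s)^n\quad(n=2,3),$$
where $\eta$ is a signed measure of polynomial growth. It *lives above $r$* if all its scales $s$ are at least $r$. These sums may diverge, but we use only their increments under local changes, which are finite.

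A *test cluster* is a finitely supported measure added to $\mathcal C_r$ as an extra cluster. It receives edges of scales above $r$ at the usual rates. For $F$ living above $r$, let $H_r(\rho;\mu_1,\dots,\mu_k)$ be the expected increment of $F$, in environment $\rho$, caused by adding the test clusters $\mu_i$. Put $f_r(\mu)=H_r(1;\mu)$.

A *leg* at $x$ is a derivative with respect to one test cluster, in the direction
$$\xi=M_r(r\nabla_x)^k\delta_x,\qquad|k|\le2 .$$
We write $\partial^nH_r$ for any derivative with $n$ legs. It is *mixed* if the legs are not all on the same test cluster.

A test cluster of mass $t$ has effect $O(t^2)$: with no edges it changes $F$ by $O(t^2)$, with one edge by $O(t)$, and two edges have probability $O(t^2)$. Hence:

**(Z)** A derivative vanishes if a test cluster of zero mass carries exactly one leg.

Consequently, if $\mu_i$ carries exactly one leg, then $\partial^nH$ is an average over $t\in[0,1]$ of $\int M^{-1}\mu_i(dy)\,\partial^{n+1}H$, evaluated at $t\mu_i$, with the new leg on that cluster at $y$. We also use the identity
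$$H(\mu+\nu)-H(\mu,\nu)=\int_0^1\!\!\int_0^1\partial_s\partial_tH(s\mu+t\nu,(1-t)\nu)\,ds\,dt,\tag{4.1}$$
in which other arguments are suppressed.

A *state* $\sigma$ consists of an environment $\rho$, test clusters with sum $\bar\mu$, and leg positions $x_a$. For a function $\phi\ge0$ set
$$h_\phi(\rho)^2=M^{-2}(\tau_{12}-\tau_{12}^\rho)(\phi\otimes\phi),\qquad Z_\phi=h_\phi(\rho)+\bar\mu(\phi)/M+\sum_a\phi(x_a).$$
Define
$$\zeta_r(x)=e^{(|x|/r)^{1/2}},\qquad\omega(x)=e^{(|x|/r)^{1/4}},\qquad W=Z_1+\log(1+Z_{\zeta_r}),\qquad\Omega=e^{\sqrt W}.$$
Let $|F|_{r,n}=\sup|\partial^nH_r|/\Omega$, the supremum being over all states and legs. Let $[F]_r$ be the same supremum over mixed derivatives with four or five legs. Our seminorms are
$$\|F\|_r^{\rm hi}=|F|_{r,4}+|F|_{r,5}+g^{-1/4}[F]_r,\qquad\|F\|_r=|F|_{r,2}+|F|_{r,3}+\|F\|_r^{\rm hi}.$$

Below, $\vartheta>0$ is arbitrary and only constants written $C_\vartheta$ depend on it. The size $W$ is monotone, and subadditive in test clusters and legs. A leg at $x$ multiplies $\Omega$ by at most $C\omega(x)$. Any fixed power of $W$ is at most $C_\vartheta\Omega^\vartheta$. Splitting according to whether $\zeta\le e^{2W}$ gives
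$$M^{-1}\bar\mu(\omega^\vartheta)+M^{-2}(\tau_{12}-\tau^\rho_{12})(\omega^\vartheta\otimes1)\le C_\vartheta\Omega^{C\vartheta}.\tag{4.2}$$
In particular, by (Z), $H_r$ and $\partial H_r$ are bounded by $C|F|_{r,2}\Omega^C$.

### 4.2 Revealing and removing clusters

**Lemma 6.** (a) Let $\sigma=(\rho;\mu;x)$ be a state at scale $r$, let $\rho\le\rho_0$, and let $z\in\mathbb Z^d$. Then
$$\mathbb E^{\rho_0}\sum_{\nu\in\mathcal C_r}\nu(z+Q)\int\nu(dy)\,\Omega(\rho e_\nu;\mu,\nu;x,y)^\vartheta\le C_\vartheta S_2\big(\Omega(\sigma)\omega(z)\big)^{C\vartheta}.$$

(b) Reveal the scale-$R$ clusters containing the test clusters of $\sigma$, and let $K$ be their sum. Let $\sigma'$ be the state at scale $R$ with these as test clusters, environment $\rho e_K$, and the same legs. Then
$$\mathbb E\,\Omega_R(\sigma')^\vartheta\le C_\vartheta\,\Omega_r(\sigma)^{C\vartheta\lambda^{-1/4}}.$$

*Proof.* We begin with two observations.

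First, let $K$ be the revealed cluster or clusters, in environment $\rho_0\ge\rho$, and let $\Phi(K)\ge0$ be increasing. Then
$$\mathbb E\big[\Phi\,h_\phi(\rho e_K)^2\big]\le\mathbb E\big[\Phi\,\big(h_\phi(\rho)^2+K(\phi)^2/M^2\big)\big].\tag{4.3}$$
To see this, take $\phi$ compactly supported, thin the configuration to $\rho$, and let $V=\sum_\nu\nu(\phi)^2$ over its clusters. The clusters inside $K$ contribute at most $K(\phi)^2$. Given $K$, the others contribute $\tau_{12}^{\rho e_K}(\phi\otimes\phi)$ on average. By Harris's inequality, $\mathbb E[\Phi V]\ge\mathbb E\Phi\cdot\tau_{12}^\rho(\phi\otimes\phi)$. This proves (4.3), and monotone convergence extends it to all $\phi$.

Write (4.3) as $\mathbb E[\Phi X]\le\mathbb E[\Phi Y]$. The variable $X$ is itself increasing, so we may replace $\Phi$ by $\Phi G(X)$ for bounded increasing $G\geq0$. Since $YG(X)\le\frac12XG(X)+YG(2Y)$, we get
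$$\mathbb E[\Phi XG(X)]\le2\,\mathbb E[\Phi YG(2Y)].\tag{4.4}$$
This extends to unbounded $G$ by truncation.

Second, suppose a measure of bounded mass on states satisfies
$$\int e^{\vartheta\sqrt{Z_1}}\le C_\vartheta e^{C\vartheta\sqrt t}\ \text{ for all }\vartheta,\qquad\int Z_\zeta\le Ce^{Ct}.\tag{4.5}$$
Then $\int\Omega^\vartheta\le C_\vartheta e^{C\vartheta\sqrt t}$. This follows from Cauchy–Schwarz and the inequality $e^{\vartheta\sqrt{\log(1+Z)}}\le C_\vartheta e^{\vartheta\sqrt{Ct}}(1+Ze^{-Ct})$.

For (a), divide by $S_2$, condition on a vertex in $z+Q$, and take $\Phi=|K|$. Then (3.2), (4.3) and (4.4) give (4.5) with $t=W(\sigma)+\sqrt{|z|/r}$.

For (b), write $J=J_{r,R}$. For $\phi\in\{1,\zeta_R\}$, (3.2) gives
$$\bar\phi(a):=\phi(a)+\int\langle\delta_a,J\nu\rangle\nu(\phi)\,\mathcal N_R(d\nu)\le C\lambda^\alpha\phi(a).$$
We claim that
$$h_{\phi,R}(\rho)\le C\lambda^{-\alpha}h_{\phi,r}(\rho).\tag{4.6}$$
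Increase $\rho$ continuously to $1$, so that the missing vertices arrive one at a time. Suppose an arrival newly connects $x$ and $y$ at scale $R$, and let $K_0$ be the scale-$r$ cluster of the new vertex. Then there is a pair $a,b\in K_0$, newly connected at scale $r$, with the following property. Either $x=a$, or $x$ is in a scale-$R$ cluster of the complement of $K_0$ adjacent to $a$; the same holds for $y$ and $b$; and the two outside clusters are distinct. By (2.1), the expected $\phi\otimes\phi$-mass of such pairs $(x,y)$ is at most $w^2\bar\phi(a)\bar\phi(b)$. Summing over arrivals proves (4.6).

Given the real clusters, each $\nu$ attaches to the test clusters independently, with probability at most $\langle\bar\mu,J\nu\rangle$. Expanding products and using (2.1) and (3.2) gives
$$\mathbb Ee^{c|K|/M_R}\le e^{C\lambda^{-\alpha}Z_1},\qquad\mathbb E\frac{K(\zeta_R)^2}{M_R^2}\le C\Big(1+\lambda^{-\alpha}\frac{\bar\mu(\zeta_R^2)}{M_r}\Big)^2 .$$
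Since $\zeta_R=\zeta_r^{1/\sqrt\lambda}$ and $\alpha>1/2$, Hölder's inequality bounds each of $\lambda^{-\alpha}\bar\mu(\zeta_R^2)/M_r$, $\lambda^{-\alpha}h_{\zeta_R,r}(\rho)$ and $\zeta_R(x_a)$ by $e^{3W/\sqrt\lambda}$. Together with (4.3), (4.4) and (4.6), this gives (4.5) with $t=W/\sqrt\lambda$. ∎

**Lemma 7.** Let $G(\rho;\nu_1,\dots,\nu_k)$ be the expectation of a function of the combined family of real and test clusters at scale $r$. Suppose $G$ satisfies (Z) and $|\partial^2G|\le\Omega^\vartheta$. Then
$$|G(\sigma)-G(1;\emptyset)|\le C_\vartheta\,g^{-1/8}\,\Omega(\sigma)^{C\vartheta}.$$

*Proof.* By (Z) and (4.2), shrinking the test clusters to zero costs $C_\vartheta\Omega^{C\vartheta}$.

Next increase $\rho$ continuously to $1$. When a vertex $z$ arrives, condition on its new cluster and on the old clusters composing it. Insert $w\delta_z$, and then join the old clusters to it one at a time. By (Z) and (4.1), this changes $G$ by at most $CM^{-2}w^2\sum\Omega^\vartheta$. The sum is over newly connected pairs $(x,y)$, including $(z,z)$.

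Each pair is newly connected at most once. By monotonicity its weight is at most $\Omega_*=\Omega(\rho e_K;K;x,y)$, where $K$ is its final cluster. These pairs have intensity $\tau_{12}-\tau_{12}^\rho$. For a large constant $B$, Hölder's inequality bounds the total change by
$$C\Big[M^{-2}(\tau_{12}-\tau_{12}^\rho)(\omega^{B\vartheta}\otimes1)\Big]^{7/8}\Big[M^{-2}\,\mathbb E\sum_K\iint K(dx)K(dy)\,\omega(x)^{-7B\vartheta}\Omega_*^{8\vartheta}\Big]^{1/8}.$$
Apply (4.2) to the first bracket. By Lemma 6(a) with $\rho_0=1$, the second is at most $C_\vartheta r^dS_2M^{-2}\Omega^{C\vartheta}\le C_\vartheta g^{-1}\Omega^{C\vartheta}$. ∎

We use Lemma 7 mainly in the following form. If all mixed derivatives with four or five legs are bounded by $B\Omega^\vartheta$, then
$$\Big|\partial^nH_r(\sigma)-\partial^n\sum_if_r(\mu_i)\Big|\le C_\vartheta Bg^{-1/8}\Omega^{C\vartheta}\qquad(n=2,3).\tag{4.7}$$
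Indeed, if the derivative is mixed, some test cluster carries exactly one leg. We use (Z) once or twice to reach four legs, and then (4.2). If it is not mixed, we apply Lemma 7 to $\partial^nH_r$ as a function of the environment and the other test clusters.

### 4.3 Only two directions survive

Call $F$ *even* if it is invariant under $x\mapsto-x$.

**Proposition 8.** Let $L$ be large. If $F$ is even, lives above $R$, and $\|F\|_R\le1$, then there are $c_2,c_3$ with $|c_n|\le C\lambda^{-n\alpha}$ and
$$\|F-c_2P_{2,r}-c_3P_{3,r}\|_r\le C\lambda^{-3\alpha-1/4}.$$
Moreover,
$$\|P_{2,R}-\lambda^{-2\alpha}P_{2,r}\|_r=o(1),\qquad\big\|P_{3,R}-\lambda^{-3\alpha}\big(P_{3,r}+3(\lambda^\alpha-1)P_{2,r}\big)\big\|_r=o(1).\tag{4.8}$$

*Proof.* Fix $\vartheta$ so small that the finitely many exponents $C\vartheta$ below are at most $1$. Take $L$ so large that each use of Lemma 6(b) produces an exponent at most $\vartheta$. Write $J=J_{r,R}$.

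**Step 1: expansion.** Differentiating a Poisson expectation in its intensity inserts an edge. So $\partial^nH_r$, for $n\le5$, is a sum of expectations in which each leg $\xi$ does one of three things.

1. It *stays*, and differentiates $H_R$ in the cluster containing its test cluster. It is then $(M_r/M_R)\lambda^{-|k|}$ times a scale-$R$ leg.
2. It *picks* a scale-$R$ cluster $\nu$, with coefficient $\langle\xi,J\nu\rangle$. We take the difference caused by joining $\nu$ to its test cluster.
3. It *pairs* with another leg $\xi'$, with coefficient $\langle\xi,J\xi'\rangle$. We take the difference caused by joining their test clusters.

We condition on the clusters containing test clusters, and then on the picked clusters in turn. The derivatives and differences then act on $H_R$ at the resulting state. A cluster is *free* if it contains no test cluster. A term is *regular* if it has no pairs and its picked clusters are free and distinct.

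For a leg at $x$ we have
$$|\langle\xi,J\nu\rangle|\le M_r\sum_z\bar J(z)\nu(z+Q),\qquad\sum_z\bar J(z)\le Cr^{-\alpha},\tag{4.9}$$
where $\bar J\geq0$ is supported within $2R$ of $x$. We also have
$$|\langle\xi,J\nu\rangle|\le C_L\,g\,|\nu|/M_R,\qquad|\langle\xi,J\xi'\rangle|\le Cg.\tag{4.10}$$

**Step 2: four and five legs.** Suppose a free cluster $\nu$ is picked exactly once. Write its difference as the integral of a derivative, by moving its mass continuously to the target cluster. This produces $\int M_R^{-1}\nu(dy)$ of a scale-$R$ leg at $y$, placed either on the target or on $\nu$. By (4.9) and Lemma 6(a), summing over $\nu$ costs
$$CM_rr^{-\alpha}S_2(R)/M_R\le C\lambda^{-\alpha},$$
and raises $\Omega_R$ to a bounded power. A staying leg costs less. After summing over the picked clusters we apply Lemma 6(b). The regular terms are thus at most $C\lambda^{-n\alpha}|F|_{R,n}\Omega_r^\vartheta$.

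In an irregular term, treat the free clusters picked once in the same way, and expand the other differences. At most five derivatives remain. By (4.10), a pair contributes $Cg$, and a leg picking a non-free cluster contributes $C_LgW_R$. For a free cluster picked several times, use (4.9) for one leg and (4.10) for the others. This supplies the factors needed for Lemma 6(a), together with a factor $g$. So every irregular term is at most $C_Lg\,\Omega_r^\vartheta$.

If the original derivative is mixed, a regular term contains only mixed derivatives of $H_R$, unless two test clusters have merged. A merger requires a direct edge or a real cluster adjacent to two test clusters. Its probability is at most
$$\langle\bar\mu,J\bar\mu\rangle+\int\langle\bar\mu,J\nu\rangle^2\mathcal N_R(d\nu)\le C_LgW_r^2 .$$
By Cauchy–Schwarz, mergers contribute at most $C_Lg^{1/2}\Omega_r^{2\vartheta}$.

Put $B=C\lambda^{-4\alpha}\|F\|_R^{\rm hi}+o(1)$. We have shown that, for $n=4,5$,
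$$|\partial^nH_r|\le B\,\Omega^{2\vartheta},\qquad\text{and}\qquad|\partial^nH_r|\le g^{1/4}B\,\Omega^{2\vartheta}\ \text{ if mixed.}\tag{4.11}$$

**Step 3: reduction to two kernels.** Let $k_n(x_1,\dots,x_n)$ be the derivative of $f_r$ at $\mu=0$ with legs $M_r\delta_{x_a}$. Apply (4.7), and then Taylor's formula in $\mu$, using (4.11) and (4.2). Up to an error $CB\Omega^{C\vartheta}$, all two- and three-leg derivatives of $H_r$ agree with those of
$$\sum_i\Big[\frac{\mu_i^{\otimes2}(k_2)}{2M_r^2}+\frac{\mu_i^{\otimes3}(k_3)}{6M_r^3}\Big].\tag{4.12}$$

**Step 4: computing the kernels.** Define commuting operators
$$U_\xi f(\mu)=\partial_\xi f(\mu)+\int\langle\xi,J\nu\rangle\big(f(\mu+\nu)-f(\mu)\big)\,\mathcal N_R(d\nu).$$
We claim that for $n=2,3$,
$$\partial_{\xi_1}\cdots\partial_{\xi_n}f_r(0)=U_{\xi_1}\cdots U_{\xi_n}f_R(0)+o(1)\,\Omega_r^{\vartheta}.\tag{4.13}$$
Discard the irregular terms. Since $[F]_R\le g_R^{1/4}$, (4.7) at scale $R$ lets us replace $H_R$ by $\sum_if_R(\mu_i)$ in the regular terms, at cost $C_Lg^{1/8}\Omega_r^\vartheta$. The result is the main term of (4.13), except that the picked clusters are distinct clusters of one configuration instead of being integrated independently.

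Condition on all picked clusters but the last. The remaining sum is $\mathbb E^\rho\sum_\nu\Phi(\nu)$, where
$$\Phi(\nu)=\langle\xi,J\nu\rangle\big(\Psi(\nu)-\Psi(0)\big)$$
and $\Psi$ is $f_R$ with the other $n-1$ operations applied. The function $\Phi$ satisfies (Z). By (4.10), its two-leg derivatives carry a factor $C_Lg$, and they involve at most four legs on $f_R$. Lemma 7 therefore replaces $\mathbb E^\rho\sum_\nu$ by $\int\mathcal N_R(d\nu)$, with an error carrying the factor $C_Lg^{7/8}$. This error is summed over the other picked clusters by Lemma 6. Repeating for each picked cluster proves (4.13).

**Step 5: gradients.** If the legs carry $m$ gradients in total, then
$$|U_{\xi_1}\cdots U_{\xi_n}f_R(0)|\le\big(C\lambda^{-n\alpha-\min(m,2)}+o(1)\big)\,\Omega_r^\vartheta.\tag{4.14}$$
For $m=0$ this is the estimate of Step 2. On a staying leg each gradient gains a factor $\lambda^{-1}$.

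On a picking leg, replace $r\nabla_{x_i}$ by $r$ times the unit lattice difference in direction $e_i$. This costs $O(1/r)=o(1)$. By periodicity of $\mathcal N_R$, the difference can be moved from $J$ to the cluster, where it becomes the change in $f_R(\mu+\nu)$ when $\nu$ is translated by $e_i$. That change is $R^{-1}$ times an integral of scale-$R$ legs with one gradient, so we again gain $\lambda^{-1}$. A second difference on the same cluster gains another $\lambda^{-1}$ and creates either a second gradient or one more leg. We do this for $\min(m,2)$ gradients and leave the others on $J$. This proves (4.14).

**Step 6: conclusion.** Take $c_n=k_n(0)/n!$. Evenness gives $\nabla k_2(0)=0$. Apply Taylor's formula in space, with (4.13) and (4.14). The function $k_2-k_2(0)$ and its rescaled gradients are at most $C\lambda^{-2\alpha-2}\Omega^{C\vartheta}$. For $k_3-k_3(0)$ the bound is $C\lambda^{-3\alpha-1}\Omega^{C\vartheta}$. Insert these in (4.12), and use (4.2) and (4.11). Since $\min(\alpha,1,2-\alpha)\ge1/4$, the first assertion follows.

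For $F=P_{n,R}$ we have $\|F\|_R\le C$ and $\|F\|_R^{\rm hi}=0$, so $B=o(1)$. Also
$$\int\langle\delta_x,J\nu\rangle|\nu|^i\,\mathcal N_R(d\nu)=(1+O(1/r))(r^{-\alpha}-R^{-\alpha})S_{i+1}(R),$$
with rescaled gradients of relative size $O(1/r)$. So, up to $o(1)\Omega^\vartheta$, (4.13) gives $k_2=2\lambda^{-2\alpha}$ and $k_3=0$ for $P_{2,R}$. For $P_{3,R}$ it gives $k_2=6\lambda^{-3\alpha}(\lambda^\alpha-1)$ and $k_3=6\lambda^{-3\alpha}$. This proves (4.8). ∎

## 5. Perturbations

A *perturbation* is a linear functional $\mathcal O$ on observables that is invariant under $x\mapsto-x$. Define
$$n_r=\frac{M^2}{S_2}\sup_{\|F\|_r\le1}|\mathcal O(F)|,\qquad a_r=\frac{M^2}{S_2}\mathcal O(P_{2,r}),\qquad b_r=\frac{M^2}{S_2}\mathcal O(P_{3,r}-3P_{2,r}).$$
The supremum may be restricted to even $F$. The factor $M^2/S_2$ grows by $(1+o(1))\lambda^{3\alpha}$ from $r$ to $R$. Thus Proposition 8 gives a constant $C_0$, independent of $L$, with $|a_r|,|b_r|\le C_0n_r$ and
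$$a_R=\lambda^\alpha a_r+o(1)n_r,\qquad b_R=b_r+o(1)n_r,\qquad n_R\le C_0\big(\lambda^\alpha|a_r|+|b_r|\big)+\tfrac14n_r .\tag{5.1}$$

There are three kinds of scale.

- The scale $r$ is *unstable* if $n_r<4C_0L^{2\alpha}|a_r|$. For large $L$, (5.1) then gives
$$a_R=(1+o(1))\lambda^\alpha a_r,\qquad n_R/|a_R|\le2C_0+\tfrac12n_r/|a_r|,\tag{5.2}$$
so $R$ is unstable too.
- It is *neutral* if it is not unstable and $n_r<4C_0|b_r|$. Then $b_R=(1+o(1))b_r$ and $n_R\le C_0|b_r|+\frac12n_r<4C_0|b_R|$, so $R$ is neutral or unstable.
- Otherwise it is *stable*, and $n_R\le\frac34n_r$.

Every ratio at least $L$ is a product of ratios in $[L,L^2]$, so these statements can be iterated to reach any scale beyond $Lr$.

**Lemma 9.** Suppose $n_\ell<\infty$. There is $c_L>0$ such that the following hold.

(a) Suppose the model is good at all scales and $a_r$ is bounded. Then either $n_r=O(r^{-c_L})$, or, for all large $r$, $b_r$ has a fixed sign and $n_r\le4C_0|b_r|$.

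(b) Suppose $a_{R_*}=b_{R_*}=0$ for some $R_*\ge L\ell$. Then $n_r\le(r/\ell)^{-c_L}n_\ell$ for $L\ell\le r\le R_*$, and $|a_\ell|+|b_\ell|\le o(1)n_\ell$.

*Proof.* In (a), no scale is unstable, by (5.2). If one scale is neutral, then all large scales are neutral, with the same sign of $b$. Otherwise all scales are stable.

In (b), the scale $R_*$ is neither unstable nor neutral, so all scales up to $R_*/L$ are stable. This gives the decay. Solving the first two relations of (5.1) backwards from $R_*$ gives the last claim. ∎

We need four perturbations. Let $\rho_z$ and $\rho_{yz}$ be the environments deleting the indicated points, and set
$$\mathcal O_+(F)=\int_QH_\ell(1;w\delta_z)\,dz,\qquad\mathcal O_q(F)=\mathcal O_+(F)-H_\ell(\rho_0;w\delta_0),$$
$$\mathcal O_w(F)=\int_Qm(dz)\,\partial_t\big|_{t=1}H_\ell(\rho_z;tw\delta_z),$$
$$\mathcal O_\ell(F)=-\frac{w^2}2\int_Qm(dz)\int_{y\ne z}m(dy)\,j_\ell(y-z)\big[H_\ell(\rho_{yz};w\delta_y+w\delta_z)-H_\ell(\rho_{yz};w\delta_y,w\delta_z)\big].$$
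They correspond to the derivative in the Poisson intensity and to $\partial_q$, $w\partial_w$ and $\ell\partial_\ell$. For each such derivative $\partial$, Russo's formula and periodicity give
$$\partial\,\mathbb EP(\mathcal C_s)=\mathcal O\Big(\sum_{z\in\mathbb Z^d}\theta_zP(\mathcal C_s)\Big),\qquad a_r=\partial\log u_r,\qquad b_r=\tfrac12\partial\log g_r .\tag{5.3}$$
At $r=\ell$ we have $M=w$ and $S_2=w^2$, and all the states above have bounded $W$. So $n_\ell\le C$ for all four perturbations. Direct evaluation gives
$$(a_\ell,b_\ell)=(0,0)\text{ for }\mathcal O_q,\qquad(2,-3)\text{ for }\mathcal O_w,\qquad(-\alpha+o(1),0)\text{ for }\mathcal O_\ell.\tag{5.4}$$

## 6. Proof of Theorem 1

Fix $L$ large and then $\delta$ small. For a local polynomial $P$, let $P_N$ have test functions $N^{-D}\phi(\cdot/N)$. For $A\ge1$ and $N\ge\ell$ put
$$E_N(P,A)=\mathbb EP_N(\mathcal C_{AN}).$$
Constants $C'$ may now depend on $P$, $\varepsilon$, $\ell$ and other fixed data, but not on $N$.

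### 6.1 Very long edges

Let $D_{xy}$ be the increment caused by adding the edge $xy$.

**Lemma 10.** In a model good at all scales, $E_N(P,A)$ is bounded uniformly in $N$ and $A$, and
$$\mathbb E\sum_{\{x,y\}}w^2\Big(1+\frac{|x|+|y|}N\Big)j_{AN}(x-y)\,\big|D_{xy}P_N(\mathcal C_{AN})\big|\le C'A^{-1/5},\tag{6.1}$$
with $C'$ independent of $A$. In particular $|E_N(P,\infty)-E_N(P,A)|\le C'A^{-1/5}$.

*Proof.* Rescale lengths by $N$ and masses by $N^D$. This preserves the form of the edge rates. Let $B$ be a ball containing the supports of the test functions. Put $m_k(A)=\int\mu(B)^k\,d\mathcal N$ and $|\mu|_*=\int(1+|x|/A)\,\mu(dx)$.

By (3.2) and $M_r\le r^D$, we have $m_k(1)\le C'$ for $k\geq2$. Also $\int\mu(B)|\mu|_*^t\,d\mathcal N\le C'A^{\alpha+(t-1)D}$ for $t\ge1$. Hölder's inequality gives, for $1\le i<k$,
$$\int\mu(B)^i|\mu|_*\,d\mathcal N\le C'm_k^{\theta}A^{\alpha+\theta\Delta},\qquad\theta=\frac{i-1}{k-1}.\tag{6.2}$$
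The values of $\theta$ for $i$ and $k-i$ sum to less than $1$. So (2.4) and (2.1) give $A\,\partial_Am_k\le C'A^{-\Delta}(1+m_k)$. Hence every $m_k$ is bounded, and by (2.1) so is $E_N(P,A)$.

Joining $\mu$ and $\nu$ changes $P$ by at most $C'\mu(B)\nu(B)\big(1+\sum_{\mu'}\mu'(B)^2\big)^{n}$ for some $n$. Expand the power, apply (2.1), and use (6.2) with $k$ large. The left side of (6.1) is then at most $C'A^{1-d-\alpha}A^{2\alpha+1/10}$. This suffices, since $d-\alpha>1.3$. ∎

Lemma 5 gives a lattice model that is good at all scales. Its susceptibility is infinite, so $w^2\ge\beta_c$ by sharpness [AB]. If $w^2>\beta_c$, uniqueness of the infinite cluster [AKN] and Harris's inequality would bound the two-point function away from zero. This contradicts Lemma 10, since $D<d$. So **the critical lattice model is good at all scales**.

We also need a bound for fixed $A$. Let $F=\int\theta_zP_N(\mathcal C_{AN})\,\eta(dz)$, where $|\eta|(z+Q)\le C'(1+|z|/N)$. A leg at $x$ sees only those $z$ within $C'N$ of $-x$. Each such $z$ contributes at most a polynomial in $W$, by (2.1) and (3.2). As $g$ is bounded below, $\|F\|_{AN}\le C'N^d$. Therefore every perturbation satisfies
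$$|\mathcal O(F)|\le C'n_{AN},\tag{6.3}$$
where $C'$ may depend on $A$.

### 6.2 The Poisson model

Consider a Poisson model that is good at all scales, and put
$$\Theta=D\,\mathcal O_w+\mathcal O_\ell-d\,\mathcal O_+ .$$
The quantities $u$ and $g$ are unchanged if we multiply the vertex intensity, $w$, $\ell$ and $r$ by $t^{-d}$, $t^D$, $t$ and $t$ respectively. By (5.3), the coordinates of $\Theta$ are therefore
$$a_r=-\dot u/u,\qquad b_r=-\dot g/(2g).$$
The first is bounded, so Lemma 9(a) applies. If $b_r$ eventually has a fixed sign, then $\int^\infty|b_r|\,dr/r<\infty$, because $\log g$ is bounded by Lemma 5. In both cases of Lemma 9(a),
$$\int^\infty n_r(\Theta)\,\frac{dr}r<\infty.\tag{6.4}$$

Let $X$ be the vector field of a one-parameter group of Möbius transformations. Then $s_X=\operatorname{div}X/d$ is affine, and
$$(x-y)\cdot(X(x)-X(y))=\bar s\,|x-y|^2,\qquad\bar s=\tfrac12\big(s_X(x)+s_X(y)\big).$$
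Let $XP$ be the derivative of $P$ when every test function $\phi$ is varied by $X\cdot\nabla\phi+Ds_X\phi$. We claim the Ward identity
$$\mathbb E\,XP(\mathcal C_R)=\Theta(F)+\mathbb E\sum_{\{x,y\}}w^2\bar s\,j_R(x-y)D_{xy}P(\mathcal C_R),\qquad F=\int s_X(z)\,\theta_zP(\mathcal C_R)\,dz.\tag{6.5}$$

To prove it, regard $\mathbb E[P(\mathcal C_R)\mid\text{vertices}]$ as a function of the positions $x$ and individual masses $w_x$ of the vertices. Apply
$$\sum_x\big(X(x)\cdot\nabla_x+Ds_X(x)\,w_x\partial_{w_x}\big)$$
and take expectations. By the Mecke formula and integration by parts, the result is $D\mathcal O_w(F)-d\mathcal O_+(F)$. The averaging over $Q$ in these functionals has no effect, because $s_X$ is affine.

On the other hand, the definition of $j_s$ gives
$$x\cdot\nabla J_{\ell,R}+(d+\alpha)J_{\ell,R}=j_\ell-j_R .$$
So the operator changes each edge rate by $w^2\bar s\,(j_\ell-j_R)$, and it changes $P$ by $XP$. The $j_\ell$ term is $-\mathcal O_\ell(F)$. Equating the two expressions proves (6.5).

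First take $X(x)=x$. The last term of (6.5) is then $R\,\partial_R\mathbb EP(\mathcal C_R)$. Applying (6.5) to $P_N$ with $R=AN$ gives
$$N\partial_NE_N(P,A)=-\Theta\Big(\int\theta_zP_N(\mathcal C_{AN})\,dz\Big).$$
By (6.3) and (6.4), $E_N(P,A)$ converges as $N\to\infty$. By Lemma 10, $E_N(P,\infty)$ converges too. Call its limit $E(P)$.

For general $X$, apply (6.5) to $P_N$ and the field $NX(\cdot/N)$. By (6.1) and (6.3),
$$|E_N(XP,A)|\le C'(A)\,n_{AN}(\Theta)+C'A^{-1/5}.$$
Let $N\to\infty$ along a sequence on which $n_{AN}(\Theta)\to0$, and then let $A\to\infty$. We obtain
$$E(XP)=0.\tag{6.6}$$

### 6.3 Transfer to the lattice

Fix a large $R_*$. In any model good up to $R_*$, suppose that
$$\mathcal O=t_0\mathcal O_q+t_1\mathcal O_w+t_2\mathcal O_\ell$$
has $a_{R_*}=b_{R_*}=0$. Lemma 9(b) and (5.4) give
$$|t_1|+|t_2|\le o(1)\big(|t_0|+|t_1|+|t_2|\big).$$
Taking $t_0=0$ shows that $(\log w,\log\ell)\mapsto(u_{R_*},g_{R_*})$ has an invertible Jacobian. So the level sets of $(u_{R_*},g_{R_*})$ are locally curves parametrised by $q$. Along them, $\log w$ and $\log\ell$ have derivatives $o(1)$.

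Follow the level curve that starts at the critical lattice model. Goodness up to $R_*$ is a closed condition. It is also open along the curve, because its inequalities are strict there:

- $g\le\delta^2/2$, by Lemma 5;
- $u$ cannot touch $1\pm\delta$ before $R_*$, again by Lemma 5;
- $u_{R_*}$ keeps its lattice value, which is interior;
- $\ell$ changes by a factor less than $2$.

So the curve reaches $q=1$. Apply Lemma 9(b), (5.3) and (6.3) to its tangent. The lattice model and the final Poisson model satisfy
$$\big|E_N^{\rm lattice}(P,A)-E_N^{\rm Poisson}(P,A)\big|\le C'N^{-c_L}\qquad(2L\ell\le AN\le R_*),$$
with $C'$ independent of $R_*$.

Let $R_*\to\infty$ along a sequence on which the Poisson parameters converge. The limiting Poisson model is good at all scales and satisfies the same bound for all large $N$. By Section 6.2 and Lemma 10, $E_N(P,A)$ and $E_N(P,\infty)$ converge in the critical lattice model, and the limit satisfies (6.6).

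### 6.4 Conclusion

Take $P$ to be a product of one statistic for each block of $\pi$. Then
$$E_N(P,\infty)=w^kN^{-kD}\sum_xG_\pi(x)\prod_a\phi_a(x_a/N),$$
which proves vague convergence. Log-convexity of moments gives $S_k\ge M^{k-2}S_2$, so $N^{d-kD}S_k(N)$ is at least a constant times $g_N^{(k-2)/2}$. This is bounded below. By (3.2), a fixed fraction of this mass comes from points within distance $C'N$ of each other. Hence the one-block limits are non-zero, and Harris's inequality extends this to all $\pi$. This proves (a).

By (6.6) and density of sums of product test functions,
$$\int\sum_a\big(X(x_a)\cdot\nabla_a+Ds_X(x_a)\big)\Phi\,dT_\pi=0\qquad(\Phi\in C_c^\infty).\tag{6.7}$$
Fix $x_1,\dots,x_k$ and an orientation-preserving $\psi$ that sends none of them to $\infty$. The maps sending a given point to $\infty$ form a submanifold of codimension $d\ge2$. So $\psi$ can be joined to the identity by a smooth path avoiding these submanifolds. Integrating (6.7) along the path proves (b) near $(x_1,\dots,x_k)$, and a partition of unity proves it in general. A coordinate reflection is a symmetry of the lattice, which covers the remaining Möbius maps.

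For (c), apply Lemma 10 on scale $tN$. It shows that the two-point limit gives mass $O(t^{d+\alpha})$ to the square of a ball of radius $t$. So it gives mass $O(t^\alpha)$ to $\{|x-y|\le t\}$ within any compact set. By Cauchy–Schwarz and the bound on $m_4$, the three-point limit gives this set mass $O(t^{\alpha/2})$. Neither limit therefore charges a diagonal. The Möbius group is transitive on pairs and on triples of distinct points, so (b) determines both measures up to constants. The constants are positive by (a). ∎

## 7. Proof of Theorem 2

Hutchcroft's cut-off model uses the kernel $(J(|x|)-J(r))_+$, where $J=J_{\ell,\infty}$. Write $\mathbb E_{\beta_c,r}$ for its expectation. Condition (CL) states that, for every $n$,
$$\mathbb E_{\beta_c,r}\sum_{x\in K}|x|^n\le C_nr^n\,\mathbb E_{\beta_c,r}|K| .$$
We use three results stated in [H2, Sections II.1 and II.2].

1. One always has $\mathbb E_{\beta_c,r}|K|\ge c\,r^\alpha$.
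2. If $d<3\alpha$ and (CL) holds, then the two displayed estimates of Theorem 2 hold.
3. If in addition $\gamma$ exists, then $\nu$ and the gap exponent exist and equal $\gamma/\alpha$ and $D\gamma/\alpha$.

Since $J_{R,\infty}\le CR^{-d-\alpha}$, Hutchcroft's cut-off kernel is at most $J_{\ell,Cr}$ for $r\ge\ell$. So (3.2) and the first result give (CL). It remains to prove that $\gamma$ exists.

Let $w_c=\sqrt{\beta_c}$. For $w<w_c$ close to $w_c$, let $\xi(w)$ be the first scale at which $u=1-\delta$. By monotonicity and Lemma 5, the model is good up to $\xi(w)$, and $\xi(w)\uparrow\infty$ as $w\uparrow w_c$. Integrating $\dot S_2\le\alpha r^{-\alpha}(1+C/r)S_2^2$ beyond $\xi(w)$ gives
$$\mathbb E_\beta|K|\asymp\xi(w)^\alpha .\tag{7.1}$$
Let $a_r(w)$ be the first coordinate of $\mathcal O_w$. At $w_c$ we have $|u-1|\le C\delta^2$, by Lemma 5. So (5.3) gives
$$\int_w^{w_c}a_{\xi(w)}(w')\,\frac{dw'}{w'}\asymp\delta.\tag{7.2}$$

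By (5.4) and (5.2), $\mathcal O_w$ satisfies $n_r\le Ca_r$ and $a_{\lambda r}=(1+o(1))\lambda^\alpha a_r$ at good scales $r\ge L\ell$. Combining this with (6.3) and (7.2) gives, for fixed $P$ and $A$,
$$\big|E_N^{w}(P,A)-E_N^{w_c}(P,A)\big|\le C'(N/\xi(w))^{c}.$$
Hence $E^w_N(P,A)$ converges as $N\to\infty$ and $N/\xi(w)\to0$. We claim that $a_{Lr}(w)/a_r(w)$ converges in the corresponding regime.

Let $\mathcal E_s$ be the perturbation that inserts extra edges at scale $s$ with rate $j_s$. Explicitly, $\mathcal E_s(F)$ is half the expected sum, over ordered pairs of distinct $\mu,\nu\in\mathcal C_s$, of $\langle1_Q\mu,j_s\nu\rangle$ times the increment of $F$ on joining them. By (4.1) and two uses of Lemma 6(a), $n_s(\mathcal E_s)\le C$. Also $a_s(\mathcal E_s)=\dot S_2/S_2\asymp1$, so the scale $s$ is unstable for $\mathcal E_s$. For $r\geq s$,
$$a_r(\mathcal E_s)=S_2(r)^{-1}\int_{y\in Q}j_s(y-z)\,d\tau_{1y|2z},$$
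with $\tau$ taken at scale $r$. For fixed $r/s$, (3.2) shows that the rescaled numerator and denominator are uniformly approximated by expectations of local polynomials. So $a_r(\mathcal E_s)$ converges as $s\to\infty$ and $s/\xi(w)\to0$.

Fix $k$, put $s=L^{-k}r$, and choose $t>0$ so that $\mathcal O=\mathcal O_w-t\mathcal E_s$ has $a_{Lr}(\mathcal O)=0$. Then none of the scales $s,Ls,\dots,r$ is unstable for $\mathcal O$. At scale $s$ this gives
$$|a_s(\mathcal O_w)-ta_s(\mathcal E_s)|\le CL^{-2\alpha}\big(a_s(\mathcal O_w)+ta_s(\mathcal E_s)\big),$$
and hence $n_s(\mathcal O)\le Ca_s(\mathcal O_w)$. By (5.1), $n(\mathcal O)$ grows by a factor at most $C_0^2+1$ per step, while $a(\mathcal O_w)$ grows by at least $L^\alpha/2$. For large $L$ we get
$$|a_r(\mathcal O)|\le C2^{-k}a_r(\mathcal O_w).$$
So the ratios $a_{Lr}/a_r$ for $\mathcal O_w$ and for $\mathcal E_s$ agree up to a relative error $C2^{-k}$. The second ratio converges and $k$ is arbitrary, which proves the claim.

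Write the limiting ratio as $L^{1/\nu}$. All the ratios lie in $[L^\alpha/2,2L^\alpha]$. Therefore $\log a_r(w')/\log r\to1/\nu$ as $r\to\infty$, uniformly over $w'$ with $\xi(w')\ge r$. By (7.2),
$$\frac{\log(w_c-w)}{\log\xi(w)}\longrightarrow-\frac1\nu .$$
With (7.1), this shows that $\gamma=\alpha\nu$ exists. ∎
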